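\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\mincr}{mincr}
\newcommand{\tM}{\widetilde M}

\numberwithin{equation}{section}

\begin{document}

\title[Minimal fillings of genus one]{Minimal fillings of genus one and
stable matchings of walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the two-dimensional minimal filling conjecture for fillings of
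Euler characteristic at least $-1$.  Thus a handle never helps to reduce
the area of a simple disk while preserving its boundary distances.  The
result holds for Riemannian and reversible Finsler metrics, and for
orientable and nonorientable fillings.  It contains the theorem of
Bangert, Croke, Ivanov and Katz on Riemannian genus one fillings of the
round circle, and it settles Cossarini's discrete filling conjecture for
the same surfaces.  We translate the problem into a count of crossings of
curves.  The crossings that can be pushed to the boundary are removed
without loss, and the remaining ones are estimated by means of a stable
matching.
\end{abstract}

\maketitle

\tableofcontents

\section{Filling with one handle: an introduction}
\label{intro}

Let $d$ be a distance function on the circle.  A {\em filling\/} of
$(S^1,d)$ is a compact connected surface $M$ with $\partial M=S^1$,
together with a metric $F$ on $M$, such that
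\[
\dist_F(x,y)\geq d(x,y)\qquad\hbox{for all } x,y\in \partial M.
\]
Our metrics are smooth reversible Finsler metrics, for instance Riemannian
ones.  Area means Holmes--Thompson area, that is, the symplectic volume of
the bundle of unit codisks divided by $\pi$.  For a Riemannian metric this
is the usual area.  The problem of finding the least area of a filling
was raised by Gromov \cite{Gr}, who proposed the following answer for the
round circle.

\begin{conjecture}
\label{fac}
An orientable Riemannian filling of the circle of length~$2\pi$, with its
intrinsic distance, has area at least $2\pi$.
\end{conjecture}

The extremal surface should be the hemisphere.  This is a limiting case of
a much wider conjecture of Burago and Ivanov \cite{BI2}, {\it cf.}
\cite{Iv3}, which we state in dimension two.  A metric on a disk is {\em
simple\/} if the boundary is strictly convex and all geodesics are
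minimizing and free of conjugate points.

\begin{conjecture}
\label{mfc}
A simple Riemannian disk has the least area among all Riemannian fillings
of its own boundary distance function.
\end{conjecture}

\begin{remark}
When the competing filling is a disk, Conjecture~\ref{fac} follows from
Pu's inequality \cite{Pu}, and Conjecture~\ref{mfc} is a theorem of Ivanov
\cite{Iv1}, valid also for Finsler metrics \cite{Iv2}.  Cossarini
\cite{Co} treated reversible Finsler fillings of the round circle by
M\"obius bands.  Bangert, Croke, Ivanov and Katz \cite{BCIK} proved
Conjecture~\ref{fac} in genus one.  Their proof depends on the conformal
structure of the filling and on the symmetry of the round metric, so it
reaches neither other disks nor Finsler metrics.  For a general simple
Riemannian disk and an orientable filling of genus $g$, Chambers \cite{Ch}
obtained the conjectured inequality up to a factor $1+2g/\pi$.
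\end{remark}

Both conjectures concern distance functions of the following kind.

\begin{definition}
A {\em chord\/} is an unordered pair of distinct points of a circle.  Two
chords are {\em linked\/} if their four ends are distinct and alternate.
Given a finite Borel measure $m$ on the set of chords, let $d_m(x,y)$ be
the measure of the set of chords linked with $\{x,y\}$, and put
\[
A(m)=\frac{2}{\pi}\,(m\times m)\{(c,c') : c \hbox{ and } c' \hbox{ are
linked}\}.
\]
\end{definition}

The surfaces with connected boundary and $\chi\geq -1$ are the disk, the
M\"obius band, and the torus and the Klein bottle with a hole.  Our main
result is the following.

\begin{theorem}
\label{main}
Let $(M,F)$ be a reversible Finsler filling of $(S^1,d_m)$ with
$\chi(M)\geq -1$.  Then
\begin{equation}
\label{maineq}
\area(M,F)\geq A(m).
\end{equation}
\end{theorem}

Given a simple disk, let $m$ be a quarter of the symplectic measure on its
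oriented maximal geodesics, pushed forward to the set of chords.  By the
formulas of Crofton and Santal\'o, {\it cf.} \cite{AB}, $d_m$ is the
boundary distance function of the disk and $A(m)$ is its area.  Hence we
obtain the following corollary.

\begin{corollary}
\label{simple}
Every simple reversible Finsler disk has the least area among all
reversible Finsler fillings of its boundary distance function with
$\chi\geq-1$.  In particular, Conjecture~\ref{mfc} holds for fillings of
genus one.
\end{corollary}

The uniform measure of mass $\pi$ on the diameters of the circle gives the
intrinsic distance, and it has $A(m)=2\pi$.

\begin{corollary}
\label{round}
Every reversible Finsler filling of the circle of length~$2\pi$ by a torus
or a Klein bottle with a hole has area at least $2\pi$.
\end{corollary}

Corollary~\ref{simple} also applies to a strictly convex planar disk in a
space with a smooth, quadratically convex norm.  It shows that no immersed
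surface with the same boundary and $\chi\geq-1$ has smaller area.  For
disks this is due to Burago and Ivanov \cite{BI1}, and the question for
surfaces with handles is discussed in \cite{Iv3}.

We do not settle either conjecture in genus two or higher;
Remark~\ref{stop} explains where the argument stops.  For Riemannian
fillings of the round circle of arbitrary genus, lower bounds short of
$2\pi$ were recently obtained in \cite{CLZ, Zu}.

A discrete form of Theorem~\ref{main} is stated in Section~\ref{walls},
and its proof is outlined in Section~\ref{outline}.  An inequality for
chord diagrams appears in Section~\ref{fold}, and the stable matching in
Section~\ref{hooks}.  The two steps of the proof occupy
Sections~\ref{step1} and~\ref{step2}.  Appendix~\ref{straighten} replaces
curves by hyperbolic geodesics, and Appendix~\ref{integral} deduces
Theorem~\ref{main} from its discrete form.

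\section{Counting walls}
\label{walls}

We use the discrete metrics of Cossarini \cite{Co}.

\begin{definition}
A {\em wall system\/} $W$ on $M$ is a finite family of immersed closed
curves and properly immersed arcs, called {\em walls}, in general
position.  The number of its double points is denoted by $\cro(W)$.  The
endpoints of the arcs are the {\em ends\/} of $W$.  They divide $\partial
M$ into {\em gaps}.  For gaps $x,y$, let $d_W(x,y)$ be the least number of
times that a generic path from $x$ to $y$ crosses $W$.
\end{definition}

A {\em chord diagram\/} $\lambda$ is a finite set of chords of $\partial
M$ with no common ends.  Let $\cro(\lambda)$ be the number of its
unordered linked pairs, and $d_\lambda(x,y)$ the number of its chords
separating $x$ from $y$.  We say that $W$ {\em dominates\/} $\lambda$ if
every end of $\lambda$ is an end of $W$, and $d_W(x,y)\geq d_\lambda(x,y)$
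for all gaps $x,y$ of $W$.

\begin{theorem}
\label{discrete}
If $\chi(M)\geq -1$ and $W$ dominates $\lambda$, then
$\cro(W)\geq\cro(\lambda)$.
\end{theorem}

On a surface made of squares, the midlines of the squares form a wall
system.  Taking for $\lambda$ the diagram of $n$ diameters, we obtain the
case $\chi\geq-1$ of the discrete filling conjecture of \cite{Co}.

\begin{corollary}
Let $M$ be a surface made of squares with $\chi(M)\geq-1$.  Suppose its
boundary is a cycle of length $2n$ which is isometrically embedded in the
$1$-skeleton.  Then $M$ has at least $n(n-1)/2$ squares.
\end{corollary}

It is enough to treat $\chi(M)=-1$, since we may add a handle or a
crosscap in the complement of $W$.  We will prove the following apparently
weaker statement.

\begin{proposition}
\label{weak}
Let $\chi(M)=-1$.  Suppose $W$ dominates $\lambda$, and both have the same
$2n$ ends.  Then $\cro(\lambda)\leq \cro(W)+7n$.
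\end{proposition}

Superfluous ends are removed by the next lemma.

\begin{lemma}
\label{cap}
Suppose $W$ dominates $\lambda$.  Let $e,e'$ be consecutive ends of~$W$
such that either $\{e,e'\}$ is a chord of $\lambda$, or neither is an end
of $\lambda$.  Join the walls at $e$ and $e'$ by a small arc pushed into
the interior, and delete the chord if there is one.  Then domination is
preserved, and so are $\cro(W)$ and $\cro(\lambda)$.
\end{lemma}

\begin{proof}
Let $u,w$ be the gaps on the outer sides of $e,e'$.  The only new
possibility for a path is to pass between $u$ and $w$ for free.  Since
$d_\lambda(u,w)=0$, domination follows from the triangle inequality for
$d_\lambda$.  The deleted chord is linked with no other.
\end{proof}

\begin{proof}[Deduction of Theorem~\ref{discrete} from
Proposition~\ref{weak}]
Let $k$ be even.  Replace each wall by a band of $k$ parallel strands, and
each chord by $k$ parallel chords.  The resulting $W_k$ and $\lambda_k$
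have $k^2$ times as many crossings as $W$ and $\lambda$.  We claim that
$W_k$ dominates $\lambda_k$.

Let $z$ be a gap of $W$.  By domination, the function $d_\lambda(z,\cdot)$
extends to a function $\varphi$ on the faces of $W$ which changes by at
most~$1$ across each wall.  Interpolate $k\varphi$ linearly across the
bands, and bilinearly where two bands cross.  The resulting function on
the faces of $W_k$ changes by at most $1$ across each strand, and equals
$d_{\lambda_k}(z,\cdot)$ on the boundary.  Therefore
\[
d_{W_k}(x,y)\geq d_{\lambda_k}(z,x)-d_{\lambda_k}(z,y)
\]
for all gaps $x,y$ of $W_k$.  If $y$ is a gap of $W$, take $z=y$.
Otherwise $y$ lies inside a band, and we take for $z$ one of the two gaps
next to this band, in such a way that no chord separates $y$ from both $x$
and $z$.  The right hand side is then $d_{\lambda_k}(x,y)$, proving the
claim.

By Lemma~\ref{cap}, the ends of $W_k$ not used by $\lambda_k$ can be
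removed in consecutive pairs.  If $\lambda$ has $n$ chords,
Proposition~\ref{weak} now gives $k^2\cro(\lambda)\leq k^2\cro(W)+7kn$.
Let $k\to\infty$.
\end{proof}

\section{Outline of proof of Proposition~\ref{weak}}
\label{outline}

From now on $\chi(M)=-1$.  Fix a hyperbolic metric on $M$ whose boundary
is strictly convex and equidistant from a closed geodesic.  The universal
cover $\tM$ is a convex subset of the hyperbolic plane, on which the free
group $\Gamma=\pi_1(M)$ acts freely.  Adding the limit set turns $\tM$
into a closed disk.  The boundary circle of this disk contains the
components of $\partial\tM$, which we call {\em shores}.

Take finitely many geodesic arcs in $M$ with distinct ends on $\partial
M$, and finitely many primitive closed geodesics with multiplicities.
Replace each closed geodesic of multiplicity $k$ by a thin band of $k$
parallel strands, and perturb to remove triple points.  We call the
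resulting wall system {\em straight}, and the lifts of its walls {\em
lines}.  Lines are embedded.  Two lines cross once if their endpoints are
linked, and are disjoint otherwise.  Thus $\cro(W)$ is the number of
$\Gamma$-orbits of unordered linked pairs of lines.

For lifts $\tilde x,\tilde y$ of gaps $x,y$, let $s(\tilde x,\tilde y)$ be
the number of lines separating them.  A straight system {\em strongly
dominates\/} $\lambda$ if it has the same ends and
\begin{equation}
\label{strong}
s(\tilde x,\tilde y)\geq d_\lambda(x,y)\qquad\hbox{for all }\tilde
x,\tilde y.
\end{equation}
This implies domination.  A straight system is {\em peeled\/} if no line
has both ends on the same shore, and any two lines which end on a common
shore are disjoint.

\medskip
{\bf Step 1:} A minimal counterexample to Proposition~\ref{weak} may be
taken to be peeled and strongly dominating.  The reason is that a crossing
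which can be pushed to the boundary can be removed from $W$ at the price
of at most one crossing of $\lambda$.

\medskip
{\bf Step 2:} A peeled system satisfies the proposition.  We follow the
walls inwards from their ends, and stop them according to a stable
matching.  This pairs the ends by essential arcs which do not cross each
other, and whose total length is at most $\cro(W)+n$.  Since $\chi(M)=-1$,
almost all of these arcs run from one boundary interval to the
complementary one.  For such a pairing, the sum of the distances
$d_\lambda$ between partners is at least $\cro(\lambda)-4n$.

\section{Near optimal diagrams and the fold}
\label{fold}

We first show that a pairing across a cut detects all crossings of a chord
diagram.  Let $\lambda$ have $n$ chords, and divide its ends into two
complementary intervals $I$ and $J$, one of which may be empty.  Let $p$
be a gap where the intervals meet (any gap, if one of them is empty).
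Number the ends in $I$ by $1,2,\ldots$, starting from~$p$, and number
those in $J$ in the same way, going in the opposite direction.  Denote the
number of an end $e$ by $h(e)$.  Thus $h$ folds the circle onto a segment.
Let $g(e)$ be the gap which follows $e$ in the direction of the numbering.

\begin{lemma}
\label{dg}
We have $\displaystyle \cro(\lambda)\leq\sum_{\{a,b\}\in\lambda}
|h(a)-h(b)|$.
\end{lemma}

When every chord joins $I$ to $J$, this is the inequality of Diaconis and
Graham \cite{DG} between the number of inversions and the total
displacement of a permutation.

\begin{proof}
Order the ends linearly by $h$, breaking ties arbitrarily.  Each chord
spans a segment of this order.  Initial segments of the order are
intervals of the circle, so the spans of two linked chords overlap.  In
that case, two of their four ends lie strictly inside the span of the
other chord.  Since $h$ takes each value at most twice, at most
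$2|h(a)-h(b)|$ ends lie strictly inside the span of $\{a,b\}$.  Summing
over the chords proves the lemma.
\end{proof}

\begin{example}
\label{diam}
Let $\lambda$ consist of $n$ diameters, the discrete model of the
hemisphere, and let $|I|=|J|=n$.  The two sides in Lemma~\ref{dg} are
$n(n-1)/2$ and $\lfloor n^2/2\rfloor$.  Thus nothing is lost at leading
order.
\end{example}

A {\em fractional pairing\/} of the ends is a finite family of pairs
$f=\{e,e'\}$, with repetitions and with $e=e'$ allowed, carrying weights
$w_f>0$ such that the total weight at every end is $1$.  Here a pair
$\{e,e\}$ counts twice at~$e$.  In particular, $\sum_f w_f=n$.

\begin{lemma}
\label{folding}
Consider a fractional pairing in which the pairs not joining $I$ to $J$
have total weight at most $2$.  Then
\[
\cro(\lambda)\leq \sum_{f=\{e,e'\}} w_f\,
d_\lambda\bigl(g(e),g(e')\bigr)+4n .
\]
\end{lemma}

\begin{proof}
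To a chord $c=\{a,b\}$ we associate a set $S_c$ of ends.  If $a,b$ lie in
the same interval and $h(a)<h(b)$, it consists of the ends $e$ of that
interval with $h(a)\leq h(e)<h(b)$.  If $a\in I$ and $b\in J$, put
\[
S_c=\{e\in I: h(e)<h(a)\}\cup\{e\in J: h(e)<h(b)\}.
\]
In both cases, $c$ separates $g(e)$ from $g(e')$ if and only if exactly
one of $e,e'$ lies in $S_c$.  Moreover,
\[
\bigl|\,|S_c\cap I|-|S_c\cap J|\,\bigr|=|h(a)-h(b)|.
\]
Compute the difference on the left by adding up the weights at the ends
in $S_c$.  A pair joining $I$ to $J$ contributes $\pm w_f$ if exactly one
of its ends lies in $S_c$, and nothing otherwise.  The remaining pairs
contribute at most $4$ in absolute value.  Hence
\[
|h(a)-h(b)|\leq 4+\sum \bigl\{ w_f : c \hbox{ separates } g(e)\hbox{ from
}g(e')\bigr\}.
\]
Now sum over $c$ and apply Lemma~\ref{dg}.
\end{proof}

\section{Finding short arcs that do not cross}
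\label{hooks}

Let $W$ be a peeled system with $2n$ ends.  We work in $\tM$.  The
crossings of lines are called {\em vertices}.  They divide the lines into
{\em edges}, and we mark the midpoint of each edge.  A {\em ray\/} is a
compact line traversed with unit speed from one of its two ends.  The
$\Gamma$-orbits of rays correspond to the ends of $W$.

\begin{definition}
A {\em meeting\/} consists of two distinct rays and a common point, called
the {\em junction}, of one of the following two types:
\begin{enumerate}
\item
the rays lie on different lines, and the junction is their crossing;
\item
the rays lie on the same line, and the junction is the midpoint of one of
its edges.
\end{enumerate}
The {\em hook\/} of the meeting is the path which follows one ray to the
junction, and then follows the other ray back to the boundary.
\end{definition}

Since $W$ is peeled, every hook joins two different shores.  For an orbit
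$f$ of meetings, let $\ell(f)$ be the number of vertices on the hook, not
counting the junction.  The two rays determine a pair of ends of $W$.

\begin{proposition}
\label{match}
One can select orbits $f$ of meetings, and weights $w_f>0$, so that the
following conditions hold:
\begin{enumerate}
\item
the corresponding pairs of ends form a fractional pairing;
\item
if two selected meetings involve four distinct rays, then the endpoints of
their hooks are not linked;
\item
$\sum_f w_f\,\ell(f)\leq\cro(W)+n$.
\end{enumerate}
\end{proposition}

The rays will be stopped before they cross one another, as in the
motorcycle graphs of \cite{EE}.  To obtain a pairing at the same time, we
let each ray prefer early meetings to late ones, and take a fractional
stable matching.  Its existence is guaranteed by Scarf's lemma \cite{Sc},
which we use in the following form, {\it cf.} \cite{AF}.

\begin{lemma}[Scarf]
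\label{scarf}
Let $(Q_{ef})$ be a finite nonnegative matrix with no zero row or column.
Suppose each row $e$ is given a linear order on the columns $f$ with
$Q_{ef}>0$.  Then there is a vector $w\geq0$, with $(Qw)_e\leq 1$ for
all~$e$, having the following property.  For every column $f$ there is a
row~$e$ such that $Q_{ef}>0$, $(Qw)_e=1$, and no column $f'$ with
$Q_{ef'}w_{f'}>0$ comes after $f$ in the order of $e$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{match}]
The rows are the ends of $W$, and the columns are the orbits of meetings.
Let $Q_{ef}\in\{0,1,2\}$ be the number of rays of a meeting $f$ which
start over $e$.  The {\em time\/} of $f$ at $e$ is the time at which such
a ray reaches the junction; if $Q_{ef}=2$, we take the larger of the two
times.  Each row orders its columns by increasing time, with ties broken
arbitrarily.  Take $w$ from Lemma~\ref{scarf}, and select the orbits with
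$w_f>0$.

Let $e$ be an end, and $\bar e$ the other end of its wall.  Consider the
meeting~$f$ at the midpoint of the edge adjacent to $\bar e$.  It is the
first column in the order of $\bar e$.  The row provided for $f$ by
Lemma~\ref{scarf} is either $e$ or~$\bar e$, and in the second case
$w_f=1$.  In both cases $(Qw)_e=1$.  This proves (1).

Let $T_e$ be the largest time at $e$ of a selected meeting.  We say that a
ray starting over $e$ {\em passes\/} the points that it reaches strictly
before time $T_e$.  The conclusion of Lemma~\ref{scarf} gives the
following stability property:
\begin{equation}
\label{stable}
\hbox{no meeting has its junction passed by both of its rays.}
\end{equation}
On the other hand, each ray of a selected meeting passes all points before
the junction.

Let $t_e$ be the number of vertices passed by a ray starting over $e$.
By~\eqref{stable}, two rays which pass the same vertex are the two rays of
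one line.  On a given line this happens for at most one vertex, for
otherwise both rays would pass a midpoint.  There are $n$ orbits of
compact lines, so $\sum_e t_e\leq \cro(W)+n$.  A selected meeting with
ends $e,e'$ satisfies $\ell(f)\leq t_e+t_{e'}$.  Together with (1), this
proves (3).

To prove (2), let $P$ and $P'$ be selected hooks with rays $r_1,r_2$ and
$r_3,r_4$, all distinct.  Disjoint hooks have unlinked endpoints.  So
suppose that the part of $P$ on $r_1$ and the part of $P'$ on $r_3$ have a
common point $z$.

Assume first that $r_1$ and $r_3$ lie on the same line.  As the four rays
are distinct, both junctions are vertices.  The two parts cannot share an
edge, since both rays would pass its midpoint.  Hence $z$ is the junction
of both hooks, and $r_2,r_4$ are the two rays of the other line through
$z$.  Thus $P$ and $P'$ bound opposite corners at $z$ and meet nowhere
else.  Rounding the corners makes them disjoint, as required.

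Now assume that $r_1$ and $r_3$ lie on different lines.  By
\eqref{stable}, one of them, say $r_1$, does not pass $z$.  Then $z$ is
the junction of $P$, so $r_2$ lies on the same line as $r_3$.  The
previous case applies to $r_2$ and $r_3$.
\end{proof}

\section{Proof of wall counting: Step 1}
\label{step1}

Suppose Proposition~\ref{weak} fails.  Choose a counterexample
$(W,\lambda)$ with $n$ minimal and, subject to this, with $\cro(W)$
minimal.  Clearly $n\geq2$.  By Lemma~\ref{cap},
\begin{equation}
\label{noshort}
\hbox{no chord of $\lambda$ joins two consecutive ends.}
\end{equation}
By Proposition~\ref{straight} of Appendix~\ref{straighten}, we may assume
that $W$ is straight and strongly dominates $\lambda$.  The next lemma
adapts the familiar removal of a boundary triangle from an arrangement of
pseudolines.

\begin{lemma}
\label{adjacent}
The lines issuing from two consecutive ends on a shore are distinct and
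unlinked.
\end{lemma}

\begin{proof}
Let $\tilde u,\tilde e,\tilde v,\tilde e',\tilde w$ be consecutive gaps
and ends on a shore, lying over $u,e,v,e',w$.  If one line joined $\tilde
e$ to $\tilde e'$, we would have $d_\lambda(u,w)\leq s(\tilde u,\tilde
w)=0$.  Then $\{e,e'\}$ would be a chord, contrary to~\eqref{noshort}.

Suppose the two lines are linked.  Exchange their ends $\tilde e$ and
$\tilde e'$, and do the same at every lift of $v$.  This defines a new
straight system $W'$ with the same ends.  Linking is affected only for the
pairs of lines which end on the two sides of a lift of $v$.  Each such
pair does so at just one lift, since a deck transformation preserving a
pair of compact lines is trivial.  Hence exactly one orbit of linked pairs
disappears, and
\[
\cro(W')=\cro(W)-1.
\]

By \eqref{noshort}, the chords of $\lambda$ at $e$ and $e'$ are distinct.
If they are linked, exchange their ends $e$ and $e'$; otherwise leave them
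as they are.  In the resulting diagram $\lambda'$ these two chords are
unlinked, and
\[
\cro(\lambda')\geq\cro(\lambda)-1.
\]

We check that $W'$ strongly dominates $\lambda'$, writing $s'$ for its
separation numbers.  For gaps other than $v$, neither side of
\eqref{strong} has changed.  For two lifts of $v$ there is nothing to
prove.  Let $y\neq v$.  Since the chords of $\lambda'$ at $e$ and $e'$ are
unlinked, one of them does not separate $v$ from $y$.  By symmetry, assume
it is the chord at $e$.  Then it separates $u$ from~$y$, so for every lift
$\tilde y$ we have
\[
d_{\lambda'}(v,y)=d_{\lambda'}(u,y)-1\leq s'(\tilde u,\tilde y)-1\leq
s'(\tilde v,\tilde y).
\]
Thus $(W',\lambda')$ is a counterexample with fewer crossings, a
contradiction.
\end{proof}

\begin{lemma}
\label{peeled}
The system $W$ is peeled.
\end{lemma}

\begin{proof}
Suppose some line has both ends on a shore $B$, and choose one with the
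fewest ends between them.  By Lemma~\ref{adjacent}, there is at least one
end between them.  The line issuing from the first such end cannot return
within the same interval, by minimality.  So it is linked with the chosen
line, contrary to Lemma~\ref{adjacent}.

Thus all lines issuing from $B$ terminate in the complementary arc of the
boundary circle.  Consecutive ones are unlinked, so their terminal points
move monotonically along this arc.  Hence any two of them are unlinked.
\end{proof}

\section{Proof of wall counting: Step 2}
\label{step2}

Apply Proposition~\ref{match} to the peeled system $W$.  The topology of
$M$ enters through the following lemma.

\begin{lemma}
\label{cut}
The ends of $W$ can be divided into complementary intervals $I$ and $J$ so
that the selected pairs not joining $I$ to $J$ have total weight at most
$2$.
\end{lemma}

\begin{proof}
To each selected hook, associate the common perpendicular of the two
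shores that it joins.  Two distinct perpendiculars are disjoint.  This is
clear if they share a shore, and follows from Proposition~\ref{match}(2)
if they do not.  Hence they project to disjoint, simple, essential,
pairwise nonhomotopic arcs in $M$.  Since $\chi(M)=-1$, this family
extends to a family of three such arcs $a,b,c$, perpendicular to the
boundary, which cut $M$ into two hexagons.  The sides of each hexagon lie
alternately on the arcs and on $\partial M$.

The six feet of the arcs on $\partial M$ spell a cyclic word in which each
of the letters $a,b,c$ occurs twice.  We claim that some three consecutive
letters are distinct.  Suppose not.  A subword $aba$ would have to
continue as $abab$ and then as $ababc$, which is impossible.  The same
applies to any two letters, so every letter is adjacent to its twin, and
the word is $aabbcc$ up to renaming.  Now a subword $aa$ comes from a
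hexagon with two sides on $a$.  A hexagon has only three sides on the
arcs, so it accounts for at most one doubled letter.  As there are only
two hexagons, the claim follows.

Therefore the feet split into two consecutive triples, and each arc has
one foot in each triple.  Fix a shore $B$, and number the lifted triples
along $B$ by the integers.  The generator of the stabilizer of $B$ shifts
these numbers by $2$.

For a ray $r$ starting on $B$, consider the selected hooks involving $r$,
and the feet on $B$ of their perpendiculars.  Let $N(r)$ be the set of
numbers of the triples containing these feet.  It is nonempty by
Proposition~\ref{match}(1).  If $r$ precedes $r'$ along $B$, then
\begin{equation}
\label{monotone}
\max N(r)\leq \min N(r').
\end{equation}
Indeed, take selected hooks from $r$ and from $r'$.  If they lead to the
same shore, they have the same perpendicular.  Otherwise they involve four
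distinct rays, so they are unlinked, and they leave $B$ in the same order
as their perpendiculars.

Put an end in $I$ or $J$ according as $\min N(r)$ is even or odd, where
$r$ starts on $B$ over this end.  By \eqref{monotone} and periodicity, $I$
and $J$ are intervals, and there are at most two ends for which $N(r)$ has
more than one element.  A selected pair which avoids these exceptional
ends joins $I$ to $J$, because its arc has a foot in each triple.  The
other pairs have total weight at most $2$.
\end{proof}

We can now finish the proof of Proposition~\ref{weak}.  Define the gaps
$g(e)$ from $I$ and $J$ as in Section~\ref{fold}.  Let $f$ be a selected
meeting with ends $e,e'$, and lift $g(e),g(e')$ to gaps adjacent to the
two endpoints of its hook.  A line separating these lifts either carries
one of the two rays, or crosses the hook at a vertex other than the
junction.  By \eqref{strong},
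\[
d_\lambda\bigl(g(e),g(e')\bigr)\leq \ell(f)+2.
\]
Lemma~\ref{folding} and Proposition~\ref{match}(3) give
\[
\cro(\lambda)\leq\sum_f w_f\bigl(\ell(f)+2\bigr)+4n\leq \cro(W)+7n.
\]
This contradicts the choice of $(W,\lambda)$, and proves
Proposition~\ref{weak} and Theorem~\ref{discrete}. \qed

\begin{remark}
\label{stop}
Step 1 and Proposition~\ref{match} are valid whenever $\chi(M)<0$.  The
proof of Lemma~\ref{cut} is not: already in genus two there are three
disjoint essential arcs with boundary word $aabbcc$.  The pairing may then
fold the boundary onto a tripod instead of a segment.  For the diagram of
Example~\ref{diam} and a tripod with equal legs, the distances between
partners add up to about $n^2/3$ rather than $n^2/2$.  A proof in higher
genus along these lines would have to recover the difference from
information that we have not used.
\end{remark}

\appendix

\section{Straightening the walls}
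\label{straighten}

A homotopy of the walls may decrease distances.  To prevent this, we first
reconnect the walls at their crossings, using a theorem of de~Graaf and
Schrijver \cite{GS}.  For closed curves $C,D$ on a surface, let
$\mincr(C,D)$ be the least number of intersections, with multiplicities,
of curves freely homotopic to them.  For an embedded graph $G$, let
$\mincr(G,D)$ be the least number of intersections with $G$ of a curve
which is freely homotopic to $D$ and avoids the vertices.

\begin{theorem}[de Graaf--Schrijver]
\label{gs}
Let $\Sigma$ be a closed surface, orientable or not, with finitely many
points removed.  Let $G\subset\Sigma$ be a finite graph with all degrees
even.  Then there are closed curves $C_1,\ldots,C_k$ in $G$, which
together traverse each edge exactly once, such that
\[
\mincr(G,D)=\sum_i\mincr(C_i,D)
\]
for every closed curve $D$ on $\Sigma$.
\end{theorem}

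\begin{proposition}
\label{straight}
For every wall system $W$ on $M$ there is a straight system $W'$ with the
same ends, such that $\cro(W')\leq\cro(W)$ and the separation numbers of
$W'$ satisfy $s(\tilde x,\tilde y)\geq d_W(x,y)$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the double of $M$, with two points removed from each
gap~$x$.  Let $\sigma_x\subset x$ be the open segment between these
points.  Apply Theorem~\ref{gs} to the double $G$ of $W$, adding vertices
of degree two where necessary.  The parts of the curves $C_i$ lying in $M$
are arcs and closed curves which traverse each edge of $W$ once.  Discard
the contractible closed curves.  Replace the others by closed geodesics,
counting a $j$-fold cover of a primitive geodesic with multiplicity $j$.
Replace the arcs by geodesics homotopic to them with fixed ends.  This
defines $W'$.

The lines of $W'$ correspond to the lifts of these parts, and have the
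same endpoints.  Two lifts with linked endpoints must meet at a lifted
double point of $W$.  Only two passages go through each such point.  Hence
$\cro(W')\leq\cro(W)$.

Let $x\neq y$ be gaps.  The lifts $\tilde x,\tilde y$ determine a homotopy
class of paths from $\sigma_x$ to $\sigma_y$.  Let $\alpha$ be a path in
this class with the least number $L$ of crossings with $W$, and let $D$ be
its double.  We claim that
\begin{equation}
\label{twoL}
\mincr(G,D)\geq 2L.
\end{equation}
The lifts of the components of $\partial M\cap\Sigma$ cut the universal
cover of $\Sigma$ into pieces arranged in a tree.  A lift of $D$ crosses
lifts $\ldots,\sigma_0,\sigma_1,\sigma_2,\ldots$ of $\sigma_x$ and
$\sigma_y$ alternately, without backtracking.  It is invariant under a
deck transformation $\gamma$ which shifts the indices by $2$.  The
corresponding lift of any curve homotopic to $D$ therefore meets
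$\sigma_0$ at some point $q$, and meets $\sigma_1$ between $q$ and $\gamma
q$.  Project these two subpaths to $\Sigma$ and fold them onto $M$.  We
obtain two paths in the class of $\alpha$, up to orientation, and each
crosses $W$ at least $L$ times.  This proves \eqref{twoL}.

On the other hand, straighten both $D$ and the curves $C_i$ inside $M$,
and leave them unchanged in the other half of $\Sigma$.  This shows that
\[
\sum_i\mincr(C_i,D)\leq s(\tilde x,\tilde y)+L .
\]
By Theorem~\ref{gs} and \eqref{twoL}, $s(\tilde x,\tilde y)\geq L\geq
d_W(x,y)$.
\end{proof}

\section{Random geodesics and integral geometry}
\label{integral}

The approximation of reversible metrics by wall systems is due to
Cossarini \cite{Co}.  We include a proof of the version that we need.

\subsection{From a metric to a wall system}

Let the points $x_1,\ldots,x_r$ divide $\partial M$ into arcs
$A_1,\ldots,A_r$, where $r\geq2$.

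\begin{proposition}
\label{approx}
Given $\epsilon>0$, there are arbitrarily large $N$ and wall systems $W$
on $M$, with no end at any $x_i$, such that
\begin{enumerate}
\item
$\cro(W)\leq N^2\left(\frac{\pi}{4}\area(M,F)+\epsilon\right)$;
\item
$W$ has at most $N(\length(A_i)+\epsilon)$ ends in $A_i$;
\item
$d_W(x_i,x_j)\geq(1-\epsilon)N\dist_F(x_i,x_j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Extend $F$ to a closed surface $X\supset M$.  The Liouville measure of the
unit cotangent bundle of $X$ has total mass $2\pi\area(X)$.  By Crofton's
formula \cite{AB}, the flux of the geodesic flow across a curve is four
times its length.  Let $\sigma$ be a geodesic segment of length $R$ with
initial vector chosen at random according to the Liouville measure, and
put $\kappa=2/(\pi\area(X))$.  For any curve $\alpha$ we then have
\begin{equation}
\label{crofton}
\mathbb E\,\#(\sigma\cap\alpha)=\kappa R\,\length(\alpha).
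\end{equation}
The expected length of $\sigma\cap M$ is $R\area(M)/\area(X)$.  Hence, for
two independent segments,
\begin{equation}
\label{santalo}
\mathbb E\,\#(\sigma\cap\sigma'\cap M)=\tfrac{\pi}{2}(\kappa R)^2\area(M).
\end{equation}

Fix a large $R$, take $k$ independent segments, and put $N=k\kappa R$.
Intersect the segments with $M$, and join each endpoint lying inside $M$
to $\partial M$ by a shortest path.  After a small perturbation we get a
wall system~$W$.

Two sufficiently short geodesic segments cross at most once.  Therefore
the joining paths take part in at most $CRk^2=CN^2/(\kappa^2R)$ crossings,
where $C$ depends only on $(X,F)$ and $M$.  They add at most
$2k=2N/(\kappa R)$ ends.  For fixed $R$, the self-crossings of the
individual segments number $O(k)$.  By \eqref{crofton}, \eqref{santalo}
and the law of large numbers, (1) and (2) hold with probability tending to
$1$ as $k\to\infty$, provided $R$ is large enough.

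For (3), cover $M$ by finitely many strictly convex open balls of $X$, of
diameter at most $1$, in which all geodesics are minimizing.  For $p,q$ in
such a ball $U$, let $n_U(p,q)$ be the number of complete passages of our
segments through $U$ which separate $p$ from $q$.  A path from $p$ to $q$
in $U$ crosses all of them.  Applying \eqref{crofton} to the geodesic from
$p$ to $q$, and ignoring the first and last unit of length of each
segment, we obtain
\[
\mathbb E\, n_U(p,q)\geq N(1-2/R)\dist_X(p,q).
\]
If $p$ and $q$ move within small balls, then $n_U$ changes by at most the
number of crossings with the boundaries of these balls, which is again
controlled by \eqref{crofton}.  So the law of large numbers holds
uniformly in $p,q$.  That is, for any $\eta>0$, with probability tending
to $1$ we have
\[
n_U(p,q)\geq N\bigl((1-2/R)\dist_X(p,q)-\eta\bigr)\qquad\hbox{for all
}U,p,q.
\]
Choose $\rho>0$ so that every ball of radius $\rho$ centered in $M$ lies
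in some $U$, and so that $\dist_X\geq(1-\epsilon/2)\dist_F$ for points of
$M$ at distance at most $\rho$ in~$X$.  Here $\dist_F$ is measured in $M$.
Subdivide a path from $x_i$ to $x_j$ in $M$ each time it first reaches
distance $\rho$ from the preceding division point.  Summing over the
pieces, we see that the path crosses $W$ at least
\[
N\bigl((1-2/R-\eta/\rho)(1-\epsilon/2)\dist_F(x_i,x_j)-\eta\bigr)
\]
times.  This gives (3) when $R$ is large and $\eta$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $\delta>0$.  Choose the points $x_i$ so that all arcs $A_i$ have
length at most $\delta$, and the chords ending at the $x_i$ have
$m$-measure zero.  For $i\neq j$, let $m_{ij}$ be the measure of the set
of chords joining $A_i$ to $A_j$.  Take $W$ from
Proposition~\ref{approx}.

The number of ends of $W$ in $A_i$ is at least the distance $d_W$ between
the endpoints of $A_i$.  Since $\dist_F\geq d_m$, it is at least
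$(1-\epsilon)N\sum_{j\neq i}m_{ij}$.  Hence we can form a chord diagram
$\lambda$, using only ends of $W$, with exactly
$\lfloor(1-\epsilon)Nm_{ij}\rfloor$ chords between $A_i$ and $A_j$ for
each pair $i\neq j$, and no other chords.  It satisfies
\[
d_\lambda(x_i,x_j)\leq(1-\epsilon)N\,d_m(x_i,x_j)\leq d_W(x_i,x_j).
\]

Let $K\leq N(\delta+\epsilon)$ be the largest number of ends of $W$ in one
arc $A_i$.  Moving two gaps to the nearby points $x_i$, we find that
$d_W\geq d_\lambda-4K$ for all pairs of gaps.  Take a thin collar of
$\partial M$ in which $W$ consists of disjoint radial segments, and add
$2K$ closed walls in it, parallel to the boundary.  The enlarged system
dominates $\lambda$.  Indeed, a path which leaves the collar acquires at
least $4K$ new crossings.  A path which stays in the collar crosses all
the radial segments along one of the two boundary arcs between its
endpoints.  By Theorem~\ref{discrete},
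\begin{equation}
\label{last}
\cro(\lambda)\leq \cro(W)+2KN\bigl(\length(\partial M)+r\epsilon\bigr).
\end{equation}

Let $\Lambda$ be the $(m\times m)$-measure of the set of linked pairs of
chords whose ends lie in four different arcs $A_i$.  For chords in this
position, linking depends only on the four arcs.  Therefore
\[
\cro(\lambda)\geq\tfrac12(1-\epsilon)^2N^2\Lambda-O(N).
\]
Div\!ide \eqref{last} by $N^2$, let $N\to\infty$, and then let
$\epsilon\to0$.  We obtain
\[
\tfrac12\Lambda\leq\tfrac{\pi}{4}\area(M,F)+2\delta\length(\partial M).
\]
As $\delta\to0$, dominated convergence gives
$\Lambda\to\frac{\pi}{2}A(m)$, proving inequality~\eqref{maineq}. \qed

\end{document}
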